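\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}
\numberwithin{equation}{section}
\swapnumbers
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\renewcommand{\qedsymbol}{$\rhd$}
\newcommand{\bbE}{\mathbb E}
\newcommand{\bbP}{\mathbb P}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbL}{\mathbb L}
\newcommand{\bbA}{\mathbb A}
\newcommand{\bfP}{\mathbf P}
\newcommand{\cp}{\mathsf{cap}}
\newcommand{\eps}{\varepsilon}
\newcommand{\lra}{\leftrightarrow}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\od}{\mathrm{od}}
\title{Box-crossing for the planar random-bond Ising model at any disorder strength}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the box-crossing property, uniformly in the boundary conditions, for the random-cluster representation of the planar Ising model with bounded i.i.d.\ couplings of self-dual law. The disorder is fixed and need not be small. It follows that the self-dual point is critical, and that typical and averaged correlations both obey power law bounds there. The proof rests on a deterministic $\ell^2$ estimate for the derivative of a boundary correlation with respect to the couplings, valid on every planar graph.
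\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\noindent{\it \S1. A marginal disorder.} Much of the fine theory of the critical planar Ising model starts from the box-crossing property of its random-cluster representation: an annulus contains an open circuit with a probability bounded below, whatever its size and its boundary conditions. For constant couplings this was proved by Duminil-Copin, Hongler \& Nolin \cite{DHN}, using Smirnov's observable \cite{Sm}.

Making the couplings i.i.d.\ destroys the exact solvability. This perturbation is marginal in the sense of Harris \cite{Ha}. Dotsenko \& Dotsenko \cite{DD} predicted that a weak disorder leaves the critical behaviour unchanged up to logarithms, and Fisch \cite{Fi} located the transition by duality, on the assumption that it is unique. On the rigorous side, Aizenman \& Wehr \cite{AW} excluded a latent heat. Chayes \& Shtengel \cite{CS} showed that at the self-dual point the magnetisation vanishes and the averaged correlations satisfy a power law lower bound.

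Such averaged bounds say little about a typical sample. They are compatible with an \emph{infinite randomness} regime, where typical correlations decay like stretched exponentials and rare samples carry the average. This is the behaviour found by Fisher \cite{Fis} for a layered disorder. The closest results known to us for a typical i.i.d.\ sample are those of Av\'erous \& Mahfouf \cite{AM} and Mahfouf \cite{Ma}. They concern a disorder that vanishes with the size $n$ of the box, with a standard deviation of order at most $n^{-1/3}$, up to logarithms. We treat here a fixed disorder of arbitrary strength.

\medskip
\noindent{\it \S2. Differentiating with respect to the noise.} Our strategy comes from the renormalisation of singular stochastic PDEs. Linares, Otto, Tempelmayr \& Tsatsoulis \cite{LOTT} and Hairer \& Steele \cite{HS} control a functional of the noise by its expectation and its noise derivative, through a spectral gap inequality. Bailleul \& Hoshino \cite{BH} made the integrability exponent of that derivative part of the structure. For the exponent $2$ the derivative is estimated pathwise, with no renormalisation, and the proof becomes a loop in which deterministic steps alternate with one use of the spectral gap.

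We carry this scheme over to the Ising model, with the couplings in the role of the noise. No regularity structure is involved. Since the disorder is marginal, the exponent $2$ is now the scale invariant one, and the derivative estimate has to hold with no loss at all in the size of the system.

\medskip
\noindent{\it \S3. Main results.} Define $J^*$ by $\sinh(2J)\sinh(2J^*)=1$. Throughout, the couplings $(J_e)$ on the square lattice satisfy the following assumption.
\begin{quote}
{\bf (SD)} They are i.i.d., take their values in an interval $[J_-,J_+]\subset(0,\infty)$, and $J_e^*$ has the same law as $J_e$.
\end{quote}
The standard example is $J_e\in\{K,K^*\}$ with equal probabilities, for any $K>0$. We write $\bbP,\bbE$ for the law of the couplings and its expectation. An \emph{annulus} is a translate of $[-m,2m]^2\setminus(0,m)^2$, with $m\ge1$, in the coordinates of Section \ref{sec:setting}. For given couplings, let $\pi(\bbA)$ be the smaller of the random-cluster probabilities of an open circuit and of a dual circuit around the annulus $\bbA$, minimised over all boundary conditions on $\bbA$.

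\begin{thm}\label{thm:rsw}
There are $c,C>0$ such that, for every annulus $\bbA$ and every $s\in(0,1)$,
$$\bbP\big(\pi(\bbA)\le s\big)\le Cs^c.$$
\end{thm}

In particular no disorder satisfying {\bf (SD)} produces an infinite randomness regime.

\begin{thm}\label{thm:power}
The Gibbs state is almost surely unique, and for $|x|\ge C$ one has
$$c\log|x|\le-\log\bbE\langle\sigma_0\sigma_x\rangle\le-\bbE\log\langle\sigma_0\sigma_x\rangle\le C\log|x|.$$
\end{thm}

The next statement justifies Fisch's assumption, and bounds the correlation length by a power of the distance to the critical point.

\begin{thm}\label{thm:critical}
Consider the plus state for the couplings $(\beta J_e)$. For $\beta>1$ one has $\bbE\langle\sigma_0\rangle^+_\beta>0$. For $\beta<1$ one has
$$\bbE\langle\sigma_0\sigma_x\rangle^+_\beta\le C\exp\big(-c(1-\beta)^C|x|\big).$$
\end{thm}

The derivative estimate behind these results involves neither randomness nor self-duality.

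\begin{thm}\label{thm:area}
Let $G$ be a finite connected planar graph with arbitrary couplings $J_e>0$, and let $u\ne v$ be two vertices on a common face. Then $p=\langle\sigma_u\sigma_v\rangle_G$ satisfies
$$\sum_e\sinh^2(J_e)\,\big(\partial_{J_e}\log p\big)^2\le8\log\big(1+p^{-2}\big).$$
\end{thm}

\medskip
\noindent{\it \S4. What is new, and what is borrowed.} To our knowledge these four statements are new. The surface used to prove Theorem \ref{thm:area} is not. It is Chelkak's s-embedding \cite{Ch}, built on Smirnov's primitive \cite{Sm}; see also \cite{KLRR} for its embedding properties, and \cite{Ma} for its deformation under a change of couplings. What we add is a weighted count of its area.

The geometric part of the proof borrows the gluing of crossings from Beffara \& Duminil-Copin \cite{BD}, and the pushing of crossings from \cite{DST,DT}. The idea that a path with no usable piece must be very long is due to Bollob\'as \& Riordan \cite{BR}. Concentration was combined with crossing arguments by Biskup, Ding \& Goswami \cite{BDG} for resistor networks. The arguments of \cite{BD,DST,DT} do not apply as they stand, because they use the symmetry of a domain found by exploration, and exploring biases the couplings inside that domain. The general theory of \cite{KT} applies to averaged measures, but it does not remove the boundary conditions. Lemmas \ref{lem:count} and \ref{lem:crooked} are our substitute.

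We do not prove conformal invariance, nor the logarithmic corrections of \cite{DD}. Diluted couplings and laws that are not self-dual are not covered by Theorems \ref{thm:rsw}--\ref{thm:critical}.

\medskip
\noindent{\it \S5. The proof in brief.} Let $\kappa$ be the mean of minus the logarithm of the probability of a long dual crossing, maximised over the scales below $n$. An interface cannot cross a rectangle much more than $\kappa$ times. This forces it to contain a piece from which long crossings can be assembled, with an \emph{averaged} probability at least $\exp(-C\kappa^{3/4})$. Theorem \ref{thm:area} and the spectral gap inequality turn this into a bound on the \emph{mean logarithm}. Hence $\kappa\le C\kappa^{3/4}$, and $\kappa$ is bounded.

\medskip
\noindent{\it \S6. Organisation.} Section \ref{sec:setting} fixes the notations. Section \ref{sec:result} introduces capacities and states the central estimate, Theorem \ref{thm:main}. Its proof is described in Section \ref{sec:mechanics}. The lemmas used there, and Theorem \ref{thm:area}, are proved in Section \ref{sec:lemmas}. Section \ref{sec:final} deduces Theorems \ref{thm:rsw}--\ref{thm:critical}. Appendix \ref{sec:app} states the results quoted from the literature.

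\section{Setting and notations}\label{sec:setting}

We draw the square lattice diagonally. A point of $\bbZ^2$ is \emph{primal} if the sum of its coordinates is even, and \emph{dual} otherwise; $\bbL$ is the set of primal points. Each unit square, or \emph{tile}, has a primal diagonal $e$, with coupling $J_e$, and a dual diagonal, with coupling $J_e^*$. Rectangles have integer corners and sides parallel to the axes. A union of tiles is identified with the graph of its primal diagonals.

An isometry of $\bbZ^2$ is \emph{even} if it preserves $\bbL$, and \emph{odd} otherwise. Even isometries preserve the law of the couplings. By {\bf (SD)}, odd isometries map the dual couplings to a field with the law of the primal ones.

The Ising measure on a finite graph $G$ has weight $\exp\big(\sum_{e=xy}J_e\sigma_x\sigma_y\big)$. The random-cluster measure $\phi_G^\xi$ gives to a set $\omega$ of open edges a weight proportional to
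$$2^{k(\omega,\xi)}\prod_{e\in\omega}(e^{2J_e}-1),$$
where $k(\omega,\xi)$ counts the clusters after the wirings $\xi$. We write $\phi_G^S$ when the set $S$ is wired and nothing else is, and $\phi^0,\phi^1$ for the free and wired boundary conditions. A dual edge is open when the primal edge of its tile is closed. A \emph{dual path} is a path of open dual edges.

In each tile, draw the two segments that join midpoints of sides and are parallel to the open diagonal. They form disjoint simple curves, the \emph{interfaces}. An arc of interface is bordered on one side by an open path and on the other by a dual path, both contained in the tiles that it visits.

Distances and diameters refer to the sup norm. The constants $c,C>0$ depend only on $J_\pm$.

\section{A bound on capacities}\label{sec:result}

\subsection{Capacities}
Let $A,B$ be disjoint sets of vertices of a finite graph $G$. Denote by $Z^{+\pm}$ the Ising partition function with spins $+$ on $A$ and $\pm$ on $B$, and set
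\begin{equation}\label{eq:cap}
\cp_G(A,B)=\log\frac{Z^{++}}{Z^{+-}}=-\log\phi_G^{A\cup B}(A\not\lra B).
\end{equation}
This quantity increases with the couplings, with $G$, with $A$ and with $B$. It is additive over subgraphs that share no edge and meet only in $A\cup B$. If $\xi$ wires only vertices of $A\cup B$ then
\begin{equation}\label{eq:xi}
\phi^\xi_G(A\lra B)\le1-e^{-\cp_G(A,B)}\le\cp_G(A,B).
\end{equation}
The following property is special to the Ising model. It allows us to shrink the sets $A$ and $B$, leaving the discarded vertices free.

\begin{lem}\label{lem:subadd}
One has $\cp_G(A_1\cup A_2,B)\le\cp_G(A_1,B)+\cp_G(A_2,B)$.
\end{lem}

For a rectangle $R$, we write $\cp(R)$ for the capacity between its bottom and top sides.

\subsection{Quads}
A \emph{quad} is a rectangle $R$ whose boundary is cut into four arcs $A,I,B,I'$, in this cyclic order. Contract the primal vertices of $A$, and those of $B$, to single vertices. In the dual graph, contract likewise the dual vertices of $I$ and of $I'$. Planar duality gives
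\begin{equation}\label{eq:dual}
e^{-\cp_R(A,B)}=\langle\sigma_I\sigma_{I'}\rangle^*=\frac{1-\langle\sigma_A\sigma_B\rangle}{1+\langle\sigma_A\sigma_B\rangle},
\end{equation}
where the star refers to the dual couplings.

If an odd isometry of $R$ maps $\{A,B\}$ to $\{I,I'\}$, the two correlations in \eqref{eq:dual} have the same law. One of them is always at least $\sqrt2-1$. So for such a \emph{symmetric} quad
\begin{equation}\label{eq:sym}
\bbE\,e^{-\cp_R(A,B)}\ge1/5.
\end{equation}
A square of odd side is symmetric under a quarter turn. By monotonicity,
\begin{equation}\label{eq:narrow}
\bbE\,e^{-\cp(S)}\ge1/5\quad\text{for every rectangle $S$ whose width is less than its height.}
\end{equation}

\subsection{The spectral gap inequality}
Theorem \ref{thm:area} bounds the Euclidean norm of the gradient of $\sqrt{\log(1+p^{-2})}$, independently of the graph. The exponential form of the spectral gap inequality for product measures, recalled in {\bf (A2)}, then shows that the mean of $\log p$ is controlled by the mean of $p$.

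\begin{prop}\label{prop:conc}
For any quad, set $\ell=1-\log\bbE\,e^{-\cp_R(A,B)}$. Then, for all $t\geq0$,
$$\bbP\big(\cp_R(A,B)>C\ell+t\big)\le2e^{-ct}.$$
In particular $\bbE\,\cp_R(A,B)\le C\ell$.
\end{prop}

\subsection{The central estimate}
Set
$$\kappa(n)=1+\sup\Big\{\bbE\,\cp(R)\;;\ R\text{ a translate of }[0,3m]\times[0,m],\ 1\le m\le n\Big\},$$
with $\kappa(n)=1$ for $n<1$. This number is finite. By rotation it also bounds the mean capacity between the long sides of the rotated rectangles.

\begin{thm}\label{thm:main}
One has $\sup_n\kappa(n)<\infty$.
\end{thm}

\section{The mechanics of the proof}\label{sec:mechanics}

\subsection{The three steps}
We bound $\kappa(n)$ in terms of itself.
\begin{itemize}
\item[] {\bf Step 1.} Capacities bound the number of crossings of an interface. So an interface has a piece with a useful shape.
\item[] {\bf Step 2.} Copies of that piece build a dual crossing that moves towards a wired boundary.
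\item[] {\bf Step 3.} Such crossings separate two short wired arcs. Proposition \ref{prop:conc} and Lemma \ref{lem:subadd} convert this into a bound on $\kappa(n)$.
\end{itemize}
Step 2 only produces averaged probabilities, whereas Step 1 needs mean capacities. The derivative estimate is what closes the loop.

Steps 1 and 2 take place in the strip $\bbR\times[0,H]$, with $H$ odd, wired on its bottom line and free on its top line. Denote by $\phi^H$ the limit of the random-cluster measures on $[-M,M]\times[0,H]$ as $M\to\infty$. It does not depend on the lateral boundary conditions, since by finite energy there are vertical dual crossings far to the left and far to the right. Set $\bfP=\bbE\,\phi^H$. This measure has four properties.
\begin{itemize}
\item[(a)] Decreasing events are positively correlated. This follows from the FKG inequality for $\phi^H$ and the Harris inequality for $\bbP$.
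\item[(b)] It is invariant under even horizontal translations and under reflections in the lines $x=k$, $k\in\bbZ$.
\item[(c)] Moving a decreasing event upwards by an even amount, within the strip, increases its probability. Indeed the wired line gets further away and the free line gets closer.
\item[(d)] The reflection $y\mapsto H-y$ exchanges the laws of the primal and dual configurations.
\end{itemize}
The outcome of the first two steps is the following statement.

\begin{prop}\label{prop:push}
The $\bfP$-probability that a dual path crosses $[0,8H]\times[0,2H/3]$ from left to right is at least $\exp\big(-C\kappa(H/100)^{3/4}\big)$.
\end{prop}

To prove it, write $\kappa=\kappa(H/100)$ and $\eps=(C_1\kappa)^{-1/3}$, for a large constant $C_1$ fixed in Step 1. If $\eps H<10^4$, opening all the dual edges of one row of tiles has probability at least $e^{-CH}$, which is enough. Otherwise we choose an even integer $\eta\in[\eps H/400,\eps H/100]$ and a multiple $s$ of $\eta$ in $[H/200,H/100]$.

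\subsection{Step 1: From capacities to a useful piece of interface}

\begin{lem}\label{lem:count}
Let $N(R)$ be the number of clusters of $\omega|_R$ that join the bottom and top sides of a rectangle $R$. For any boundary condition, $\phi_R^\xi[N(R)]\le2+8\,\cp(R)$.
\end{lem}

A \emph{passage} is an arc whose endpoints lie on two parallel lines of the grid $\eta\bbZ^2$ and which stays between them. It is vertical if these lines are horizontal, and horizontal otherwise. Its \emph{length} is the distance between the two lines. Its \emph{breadth} is its extent in the other coordinate, and its \emph{drift} is the distance between its endpoints in that other coordinate. A passage is \emph{useful} if
$$\text{breadth}\le\text{length}-20\eta\qquad\text{or}\qquad\text{drift}\ge20\eta.$$

\begin{lem}\label{lem:crooked}
An arc of diameter $\rho\ge100\eta$ that contains no useful passage contains at least $\rho/(100\eta)$ subarcs of diameter $\rho/4$ with disjoint interiors.
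\end{lem}

Let $T=[0,8H]\times[h,H-h]$ with $h=\lceil H/3\rceil$. By (d), primal and dual horizontal crossings of $T$ have the same probability. If it is at least $1/4$, Proposition \ref{prop:push} holds. Otherwise, with probability at least $1/2$, neither crossing exists. Then $T$ has a primal and a dual vertical crossing, hence an interface that crosses it vertically. This interface contains an arc $\gamma$ of diameter $s$ that starts on the line $y=H/2$.

Suppose that $\gamma$ contains no useful passage. For $C_1$ large we can apply Lemma \ref{lem:crooked} with $\rho=s$, then $s/4$, then $s/16$. We find at least $c\eps^{-3}=cC_1\kappa$ subarcs of diameter $s/64$ with disjoint interiors.

Set $m=\lfloor s/200\rfloor$. Each of these subarcs starts in a square of the grid $m\bbZ^2$ and leaves the concentric square of side $3m$. So it crosses, in the short direction, one of the four rectangles of sides $3m$ and $m$ that surround its starting square. The number of rectangles that can occur is bounded by an absolute constant, and they all lie in the strip.

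If $k$ disjoint interface arcs cross a rectangle, they cut it into $k+1$ regions, and each arc is bordered by an open crossing in one of the two adjacent regions. The rectangle then has at least $k/2$ crossing clusters. So the total number of crossing clusters in our rectangles is at least $cC_1\kappa$. By Lemma \ref{lem:count}, its $\bfP$-expectation is at most $C\kappa$. We fix $C_1$ so that, by Markov's inequality, this happens with probability at most $1/4$.

We have shown that, with probability at least $1/4$, some interface in $T$ has a useful passage of diameter at most $s$, within distance $s$ of the line $y=H/2$.

\subsection{Step 2: From a useful piece to a long crossing}
A \emph{window} is a side of a square of the grid $\eta\bbZ^2$. Consider the dual path that borders the useful passage. Record the two lines that it joins, two windows that contain its endpoints, and two transverse grid lines that confine it. There are at most $C\eps^{-6}$ possible records, so one of them has probability at least $q=c\eps^6$.

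Therefore there is a rectangle $S$ with corners in $\eta\bbZ^2$, with windows $I,I'$ on two opposite sides, such that the decreasing event
$$E=\{\text{a dual path joins $I$ to $I'$ in $S$}\}$$
has probability at least $q$, and such that one of the following holds.
\begin{itemize}
\item[--] {\it Narrow case.} The sides that carry the windows are shorter than the other two by at least $17\eta$.
\item[--] {\it Drifting case.} The windows are shifted from one another by at least $18\eta$ along these sides.
\end{itemize}

An \emph{arch} is a dual path that stays between two given parallel lines and joins two given windows on one of them, shifted from one another by at least $4\eta$. An arch and its translate by $2\eta$ along the lines have interlaced endpoints, so they meet. Hence successive translates of an arch form a connected set.

\begin{lem}\label{lem:glue}
Let $S'$ be a rectangle in the strip, with two opposite sides shorter than the other two. Let $I_1,I_2$ be disjoint windows on one of the short sides, and let $E_i$ be the event that a dual path in $S'$ joins $I_i$ to the opposite side. Then a dual path joins $I_1$ to $I_2$ in $S'$ with probability at least $\bfP(E_1)\bfP(E_2)/5$.
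\end{lem}

We claim that, in all cases, an arch between the two lines of the passage has probability at least $q^2/5$.

In the narrow case, translate $E$ by $4\eta$, to the right for a vertical passage and upwards for a horizontal one. By (b) or (c) the translate has probability at least $q$. Apply Lemma \ref{lem:glue} to the union of $S$ and its translate.

In the drifting case, use $E$ and a mirror image of $E$, which occur together with probability at least $q^2$ by (a) and (b). For a horizontal passage, reflect in the vertical axis of $S$. For a vertical passage, we can assume by (b) that $I=[x_1,x_1+\eta]$ is the lower window and that $I'$ lies further to the right; we reflect in the line $x=x_1+3\eta$. In both situations the two dual paths must cross, and their union contains an arch. The claim follows.

If the passage is vertical, $C/\eps$ horizontal translates of the arch produce the crossing of Proposition \ref{prop:push}. By (a) and (b) its probability is at least $(q^2/5)^{C/\eps}$.

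If the passage is horizontal, we use instead the upward translates of the arch by $0,2\eta,\dots,4s$. They produce a vertical dual crossing of a fixed grid rectangle of width at most $s+2\eta$ and height $2s$. By (a) and (c), and after fixing the windows of its endpoints, this event has probability at least $q'=c\eps^2(q^2/5)^{C/\eps}$. We are now in the narrow vertical case, with $q'$ in place of $q$.

All these paths stay below the height $H/2+8s<2H/3$. In every case the crossing has probability at least
$$\exp\big(-C\eps^{-2}\log(1/\eps)\big)\ge\exp\big(-C\kappa^{3/4}\big).$$
This proves Proposition \ref{prop:push}. By the even isometries, it holds for any horizontal or vertical strip of odd width $H$, and for crossings of length at most $7H$ in any position.

\subsection{Step 3: From long crossings back to capacities}
Let $R$ be a translate of $[0,3m]\times[0,m]$, with $m\le n$; we take coordinates with origin at its lower left corner. We can assume that $m$ is large, since $\cp(R)$ is bounded when $m$ is. Split $\{0,\dots,3m\}$ into at most $16$ disjoint integer intervals of length at most $m/4$. Let $A_i$ and $B_i$ be the primal vertices of the bottom and top sides whose abscissa lies in the $i$-th interval. By Lemma \ref{lem:subadd},
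\begin{equation}\label{eq:split}
\cp(R)\le\sum_{i,j}\cp_R(A_i,B_j).
\end{equation}
We show that, for all $i,j$,
\begin{equation}\label{eq:seeds}
\bbE\,e^{-\cp_R(A_i,B_j)}\ge\exp\big(-C\kappa(n)^{3/4}\big).
\end{equation}

\noindent{\it Case $i\neq j$.} Say that $A_i$ lies to the left of a line $x=k+1/2$, and $B_j$ to its right. Enlarge $R$ to a rectangle of the same height that is symmetric about this line. Let $A$ be the left half of its bottom side, and let $B$ be its right side together with the right half of its top side. The reflection in the line is odd and makes this quad symmetric. Since $A_i\subset A$ and $B_j\subset B$, the bound \eqref{eq:seeds} follows from \eqref{eq:sym}.

\smallskip
\noindent{\it Case $i=j$.} Let $[a,b]$ be the $i$-th interval. View $\phi=\phi_R^{A_i\cup B_i}$ as a measure on the band $\bbR\times[0,m]$, with all primal edges outside $R$ closed. Let $D_H$ be the event that a dual path crosses $[b,b+H]\times[0,m]$ vertically. It holds surely for the odd integer $H_0\in\{3m+1,3m+2\}$. Define $H_{l+1}$ as the smallest odd integer that is at least $2H_l/3$. After at most seven steps one has $H_l\le m/4$, and we stop there.

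On $D_{H_l}$, condition on the rightmost such crossing $\Gamma$, and on all the tiles that do not lie between the line $x=b$ and $\Gamma$. The remaining region is connected to the rest only through the line $x=b$. So its configuration is dominated by the measure on the vertical strip $[b,b+H_l]\times\bbR$, wired on the left and free on the right.

Suppose the dominating configuration has a vertical dual crossing $\Gamma'$ of $[b,b+H_{l+1}]\times[0,m]$. Then the left envelope of $\Gamma\cup\Gamma'$ realises $D_{H_{l+1}}$. Hence
$$\phi(D_{H_{l+1}})\ge g_l\,\phi(D_{H_l}),$$
where $g_l$ is the probability of $\Gamma'$ in the strip. It is a decreasing function of the couplings, and $\bbE g_l\ge\exp(-C\kappa(n)^{3/4})$ by Proposition \ref{prop:push}.

These bounds hold conditionally on the tiles to the left of $x=b$. So we can combine them with their mirror images on the left of $x=a$, which involve factors $g_l'$. We obtain a vertical dual crossing on each side of $[a,b]$, both inside a rectangle $S$ of height $m$ and width at most $3m/4$. Condition on the outermost ones in $S$. By \eqref{eq:xi}, no open path crosses the region between them vertically, with probability at least $e^{-\cp(S)}$. In that case $A_i\not\lra B_i$. Thus
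$$e^{-\cp_R(A_i,B_i)}\ge e^{-\cp(S)}\prod_lg_lg_l'.$$
All the factors decrease with the couplings. The Harris inequality and \eqref{eq:narrow} give \eqref{eq:seeds}.

\smallskip
Proposition \ref{prop:conc} turns \eqref{eq:seeds} into $\bbE\,\cp_R(A_i,B_j)\le C\kappa(n)^{3/4}$. By \eqref{eq:split} we get $\kappa(n)\le C\kappa(n)^{3/4}$. As $\kappa(n)$ is finite, Theorem \ref{thm:main} is proved.

\section{Proofs of the derivative estimate and of the lemmas}\label{sec:lemmas}

\subsection{Proof of Theorem \ref{thm:area}}

\noindent{\it \S1. Reduction to a grid.} Draw $G$ in a rectangle, with $u$ on the lower side and $v$ on the upper side. Superposing a fine grid shows that $G$ is obtained, by deleting and contracting edges, from a rectangular grid whose bottom row is identified to $u$ and whose top row is identified to $v$. Deletion and contraction are the limits $J_e\to0$ and $J_e\to\infty$. The correlation $p$ and its derivatives in the other couplings pass to these limits, and all the terms of the sum are non-negative. So it suffices to treat such a grid. We draw it with horizontal and vertical edges, and with an odd number $m$ of columns.

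\medskip
\noindent{\it \S2. The derivative is a determinant.} Let $X_i$ and $Z_i$ be the operators that flip and read the $i$-th spin of a row. Set $E_{2i-1}=X_i$ and $E_{2i}=Z_iZ_{i+1}$. Up to a constant, the transfer matrix is a product $U=U_M\cdots U_1$ with one factor $U_j=e^{tE_k}$ per edge. For a horizontal edge, $k$ is even and $t=J_e$. For a vertical edge, $k$ is odd and $t=J_e^*$. Let $\ev$ and $\od$ be the sum and the difference of the two constant rows. Then
$$p=\langle\od|U|\od\rangle/\langle\ev|U|\ev\rangle\in(0,1).$$

Define $\gamma_1=Z_1$ and $\gamma_{k+1}=E_k\gamma_k$. Explicitly,
$$\gamma_{2i-1}=(-1)^{i-1}X_1\cdots X_{i-1}Z_i,\qquad\gamma_{2i}=(-1)^{i-1}X_1\cdots X_iZ_i.$$
The operator $E_k$ anticommutes with $\gamma_k$ and $\gamma_{k+1}$, and commutes with the other $\gamma_l$. For $0\le j\le M$ and $1\le k\le2m$, set $O_k^j=U_M\cdots U_{j+1}\gamma_kU_j\cdots U_1$ and
$$v_k^j=\frac{\big(\langle\ev|O_k^j|\od\rangle,\ \langle\od|O_k^j|\ev\rangle\big)}{\langle\ev|U|\ev\rangle}\in\bbR^2.$$
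Since $\ev$ and $\od$ are fixed by every $E_{2i}$, one has $v^0_{2i+1}=-v^0_{2i}$ and $v^M_{2i+1}=v^M_{2i}$. The four remaining boundary values are
\begin{equation}\label{eq:bv}
v_1^0=(1,p),\quad v_{2m}^0=(1,-p),\quad v_1^M=(p,1),\quad v_{2m}^M=(p,-1).
\end{equation}
The factor $U_j=e^{tE_k}$ changes only two of the vectors. Write $(a,b)=(v_k^j,v_{k+1}^j)$ and $(a',b')=(v_k^{j-1},v_{k+1}^{j-1})$. With $\mathsf c=\cosh2t$ and $\mathsf s=\sinh2t$,
\begin{equation}\label{eq:boost}
a'=\mathsf ca+\mathsf sb,\qquad b'=\mathsf sa+\mathsf cb.
\end{equation}

Now replace $t$ by $\tilde t$ in this factor only, and mark the new quantities with a tilde. Set
$$W^i=\sum_l(-1)^{l+1}\det(v_l^i,\tilde v_l^i).$$
By \eqref{eq:boost} one has $W^{i-1}=W^i$ for $i\ne j$, while
$$W^{j-1}-W^j=4(-1)^{k+1}(\tilde t-t)\det(a,b)+o(\tilde t-t).$$
The boundary values give $W^0=-W^M=2(\tilde p-p)$. Hence $\partial_tp=(-1)^{k+1}\det(a,b)$.

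By Griffiths' inequality $p$ increases with $J_e$, and $J_e^*$ decreases with $J_e$. So for both kinds of edges $r:=-\det(a,b)\ge0$. Since $dJ^*/dJ=-1/\sinh2J$, one also has in both cases
\begin{equation}\label{eq:r}
\mathsf s\,r^2=\sinh(2J_e)\,(\partial_{J_e}p)^2.
\end{equation}

\medskip
\noindent{\it \S3. A tiling.} Consider the symmetric $2\times2$ matrices
$$H_k^j=\sum_{l\le k}(-1)^{l+1}v_l^j\otimes v_l^j,\qquad0\le k\le2m.$$
By \eqref{eq:boost}, the factor $U_j$ changes only $H_k$. We attach to it the closed quadrilateral $Q_j$ with successive vertices $H_{k-1}^j,\ H_k^{j-1},\ H_{k+1}^j,\ H_k^j$. Up to a common sign, its sides are
$$a'\otimes a',\quad-b'\otimes b',\quad b\otimes b,\quad-a\otimes a.$$
The sum of the cycles $Q_j$ telescopes to the polygonal line $(H_k^0)_k$ minus the line $(H_k^M)_k$. In these two lines, the sides $2i$ and $2i+1$ cancel. What remains is the quadrilateral $Q_\infty$ with vertices
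\begin{equation}\label{eq:outer}
0,\qquad\begin{pmatrix}1&p\\p&p^2\end{pmatrix},\qquad\begin{pmatrix}0&2p\\2p&0\end{pmatrix},\qquad\begin{pmatrix}p^2&p\\p&1\end{pmatrix}.
\end{equation}
It has the same form as the $Q_j$, with the vectors \eqref{eq:bv}, $e^{2t}=1/p$ and $r=2p$.

Let $\varpi$ be a linear map from symmetric matrices to $\bbR^2$ such that
$$\det\big(\varpi(a\otimes a),\varpi(b\otimes b)\big)=\det(a,b)\,\mathsf q(a,b)$$
for all vectors $a,b$ and some symmetric bilinear form $\mathsf q$. The signed area enclosed by $\varpi Q_j$ is then
\begin{equation}\label{eq:signed}
\frac r2\big(\mathsf q(a',b')-\mathsf q(a,b)\big)=\frac{r\mathsf s}2\Big(\mathsf c\,\mathsf q(a,a)+\mathsf c\,\mathsf q(b,b)+2\mathsf s\,\mathsf q(a,b)\Big).
\end{equation}

We first use the maps $\varpi_g(H)=\varpi_1(gHg^T)$ for $g\in SL_2(\bbR)$, where $\varpi_1(H)=(H_{11}-H_{22},2H_{12})$. The map $\varpi_g$ sends $a\otimes a$ to the square of the complex number $ga$. Here $\mathsf q(a,b)=2\,ga\cdot gb$, and the kernel of $\varpi_g$ is spanned by $(g^Tg)^{-1}$.

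If $r=0$ then $\varpi_gQ_j$ lies on a line. If $r>0$, we claim that it is a simple quadrilateral. Two adjacent sides come from linearly independent vectors, so they meet only at their common vertex. If two opposite sides met, the triangle inequality would make the sum of their lengths strictly larger than the sum of the other two. But \eqref{eq:boost} gives
$$|ga'|^2+|gb|^2=|gb'|^2+|ga|^2.$$
This proves the claim, and \eqref{eq:signed} shows that the quadrilateral is positively oriented. The same holds for $Q_\infty$. Winding numbers add up, so \emph{the quadrilaterals $\varpi_gQ_j$ with $r>0$ tile $\varpi_gQ_\infty$.}

Let $H$ be a vertex of some $Q_j$ with $r>0$. For every $g$, the point $\varpi_gH$ lies in the closed polygon $\varpi_gQ_\infty$. Take $g=\mathrm{diag}(\mu,1/\mu)$, rescale the coordinates, and let $\mu\to\infty$ or $\mu\to0$. The map $\varpi_g$ then tends to $(H_{11},H_{12})$ or to $(-H_{22},H_{12})$. From \eqref{eq:outer} we get
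$$0\le H_{11}\le1,\qquad0\le H_{22}\le1,\qquad0\le H_{12}\le2p.$$

Moreover $\det H\le0$. Suppose indeed that $H$ is definite. For a small symmetric matrix $Y$, choose $g=g(Y)$, continuous in $Y$, such that $\varpi_g(H-Y)=0$. The origin is a vertex of the simple polygon $\varpi_{g(0)}Q_\infty$, so near the origin there is an open sector outside this polygon. Take $Y=\tau Y_0$ with $\varpi_{g(0)}Y_0$ in the direction of that sector. For small $\tau>0$, the point $\varpi_gH=\varpi_gY$ lies outside $\varpi_gQ_\infty$, a contradiction.

Therefore $H_{11}H_{22}\le4p^2$, and
\begin{equation}\label{eq:hyp}
(H_{11}+p^2)(H_{22}+p^2)\le7p^2.
\end{equation}

\medskip
\noindent{\it \S4. Counting the area.} Fix $j$ with $r>0$. Two opposite vertices $V,V'$ of $Q_j$ have an odd lower index. Each of them exceeds each of its two neighbours by a matrix $w\otimes w$, with $w\in\{a,b,a',b'\}$. So $H_{11}$ and $H_{22}$ take their maxima $x_j$ and $y_j$ over $Q_j$ at $V$ or $V'$. Also, the two vectors $w$ attached to $V$ satisfy $w_1^2\le V_{11}$.

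By \eqref{eq:boost}, each vector attached to $V'$ is a combination of the two vectors attached to $V$. The moduli of its coefficients sum to $\mathsf c+\mathsf s$ for a vertical edge, and to $(1+\mathsf c)/\mathsf s$ for a horizontal edge. Both numbers equal $\coth J_e$. Hence $V'_{11}\le2\coth^2(J_e)V_{11}$, and the same holds with $V$ and $V'$ exchanged. Applying \eqref{eq:hyp} at the vertex where $H_{22}$ is maximal gives
\begin{equation}\label{eq:harnack}
(x_j+p^2)(y_j+p^2)\le14\,p^2\coth^2J_e.
\end{equation}

Let $w_j$ be the winding number of the image of $Q_j$ by $(H_{11},H_{12})$. By the limit $\mu\to\infty$ above, the $w_j$ are non-negative and their sum is at most the indicator function of $[0,1]\times[0,2p]$. So the integrals $I_j=\iint w_j(x,z)\,(x+p^2)^{-1}dx\,dz$ satisfy
$$\sum_jI_j\le2p\log(1+p^{-2}).$$
For this projection $\mathsf q(a,b)=a_1b_1$. With $\mathsf Q(\alpha,\beta)=\mathsf c(\alpha^2+\beta^2)+2\mathsf s\alpha\beta$, formula \eqref{eq:signed} gives
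$$I_j\ge\frac{r\mathsf s\,\mathsf Q(a_1,b_1)}{2(x_j+p^2)}.$$
The projection $(-H_{22},H_{12})$ has $\mathsf q(a,b)=a_2b_2$. In the same way, it gives numbers $I_j'$ with the same bound on their sum, and with $I_j'\ge r\mathsf s\,\mathsf Q(a_2,b_2)/(2(y_j+p^2))$.

The form $\mathsf Q$ is positive with determinant $1$, so $\mathsf Q(a_1,b_1)\mathsf Q(a_2,b_2)\ge r^2$. Together with \eqref{eq:r} and \eqref{eq:harnack}, this yields
$$\frac{I_j+I_j'}2\ge\sqrt{I_jI_j'}\ge\frac{\mathsf sr^2}{2\sqrt{14}\,p\coth J_e}=\frac{\sinh^2(J_e)\,(\partial_{J_e}p)^2}{\sqrt{14}\,p}.$$
Summing over $j$ proves the theorem, since $2\sqrt{14}<8$. \hfill$\rhd$

\subsection{Proof of Proposition \ref{prop:conc}}
By \eqref{eq:dual}, $p=e^{-\cp_R(A,B)}$ is the correlation of two vertices on a common face of a planar graph. The couplings of this graph are independent and lie in $[J_-,J_+]$. Set $F=\sqrt{\log(1+p^{-2})}$. Then
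$$\partial_eF=-\frac{\partial_e\log p}{F\,(1+p^2)},$$
and Theorem \ref{thm:area} gives $\sum_e(\partial_eF)^2\le8/\sinh^2J_-$.

As a function of one coupling $J$, one has $p=\mathcal N/\mathcal Z$, where $\mathcal N$ and $\mathcal Z$ are combinations of $\cosh J$ and $\sinh J$ with non-negative coefficients. Their Wronskian is constant, so $\partial_J\log p$ is a constant multiple of $1/(\mathcal N\mathcal Z)$. When $J$ ranges over $[J_-,J_+]$, the quantities $\mathcal N$ and $\mathcal Z$ vary by a bounded factor. Hence so do $p$, $F$ and $\partial_eF$.

It follows that the oscillations of $F$ in the individual couplings have a sum of squares at most $C$, at every point. By {\bf (A2)} applied to $\pm F$,
\begin{equation}\label{eq:gauss}
\bbP\big(|F-\bbE F|>t\big)\le2e^{-ct^2}.
\end{equation}
The event $\{p\ge\bbE p/2\}$ has probability at least $\bbE p/2\ge e^{-\ell}$, and $F\le C\sqrt\ell$ on it. Comparing with \eqref{eq:gauss} gives $\bbE F\le C\sqrt\ell$. It remains to write
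$$\log(1/p)\le F^2/2\le(\bbE F)^2+(F-\bbE F)^2$$
and to use \eqref{eq:gauss} again. \hfill$\rhd$

\subsection{Proof of Lemma \ref{lem:subadd}}
We use the four replicas of Ellis \& Monroe \cite{EM}. For a field $h\ge0$ outside $B$, let $Z_\pm(h)$ be the partition function with spins $\pm$ on $B$, and set $f(h)=\log(Z_+(h)/Z_-(h))$. Then $f(0)=0$ and $f(t\mathbf 1_A)\to\cp_G(A,B)$ as $t\to\infty$. So it suffices to prove that $\partial_{h_x}\partial_{h_y}f\le0$ for all $x,y$, since this implies $f(h+h')\le f(h)+f(h')$.

The spins of $B$ create a field $\pm b$ with $b\ge0$, so
$$\partial_{h_x}\partial_{h_y}f=\langle\sigma_x;\sigma_y\rangle_{h+b}-\langle\sigma_x;\sigma_y\rangle_{h-b}.$$
Take independent samples $\sigma^1,\sigma^2$ with field $h+b$, and $\sigma^3,\sigma^4$ with field $h-b$. Define
$$\alpha\pm\beta=\sigma^1+\sigma^2,\ \sigma^3+\sigma^4,\qquad\gamma\pm\delta=\sigma^3-\sigma^4,\ \sigma^1-\sigma^2,$$
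where the first expression goes with the upper sign. The joint weight is
$$\exp\Big(\sum_{xy}J_{xy}(\alpha_x\alpha_y+\beta_x\beta_y+\gamma_x\gamma_y+\delta_x\delta_y)+2\sum_x(h_x\alpha_x+b_x\beta_x)\Big).$$
At one site, the sixteen values of $(\alpha,\beta,\gamma,\delta)$ are the eight vectors with a single non-zero entry $\pm2$, and the eight sign vectors with product $1$. Every monomial has a non-negative sum over this set. Expanding the exponential shows that every monomial has a non-negative expectation. Finally,
$$\partial_{h_x}\partial_{h_y}f=-\langle\gamma_x\delta_y+\delta_x\gamma_y\rangle\le0.$$
\hfill$\rhd$

\subsection{Proofs of the lemmas of Steps 1 and 2}

\begin{proof}[Proof of Lemma \ref{lem:count}]
Mark each crossing cluster independently with probability $1/2$, and condition on the marked clusters. Remove them, with all their incident edges. Let $G_1,G_2,\dots$ be the parts of the remaining graph that lie between two consecutive marked clusters. They meet $\partial R$ only on its bottom and top sides. Denote by $N_i$ the number of crossing clusters in $G_i$, and by $\cp(G_i)$ the capacity between its bottom and top vertices.

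Condition also on the configuration outside $G_i$. The law on $G_i$ is then a random-cluster measure, with wirings on the bottom and top only, tilted by the factor $2^{-N_i}$. The tilt can only lower the probability of $\{N_i\ge1\}$. By \eqref{eq:xi}, this probability is at most $\cp(G_i)$. Additivity and monotonicity give $\sum_i\cp(G_i)\le\cp(R)$. So the expected number of indices $i$ with $N_i\ge1$ is at most $\cp(R)$.

Conversely, order the crossing clusters from left to right. Each of them, except the first and the last, is unmarked with two marked neighbours with probability $1/8$. It then produces such an index $i$, and distinct clusters produce distinct indices. Hence $\phi_R^\xi[N(R)-2]\le8\,\cp(R)$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:crooked}]
An arc whose extent in some coordinate is $d$ contains a passage in that direction of length at least $d-2\eta$. So our arc contains a passage $\gamma_0$ of length $h_0\ge\rho-2\eta$.

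Suppose that a passage $\gamma_i$ of length $h_i$ has been found, and say that it is horizontal. It is not useful, so its breadth exceeds $h_i-20\eta$. It therefore contains a vertical passage $\gamma_{i+1}$ of length $h_{i+1}\ge h_i-22\eta$. This passage is not useful either, so the abscissae of its endpoints differ by less than $20\eta$. The two parts of $\gamma_i$ that precede and follow $\gamma_{i+1}$ must then have horizontal extents whose sum is at least $h_i-20\eta$.

For $0\le i\le\rho/(100\eta)$ one has $h_i\ge3\rho/4$, so the construction can go on. One of the two parts has diameter at least $(h_i-20\eta)/2\ge\rho/4$, and we keep a subarc of it of diameter $\rho/4$. As the $\gamma_i$ are nested, the subarcs we keep have disjoint interiors.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:glue}]
Say that the windows lie on the bottom side, with $I_1$ to the left of $I_2$; the other cases differ only by an isometry of the picture. Fix the couplings. On $E_1\cap E_2$, let $\Gamma_1$ be the leftmost dual crossing from $I_1$, and $\Gamma_2$ the rightmost dual crossing from $I_2$. If they meet, the two windows are joined.

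Otherwise, condition on $\Gamma_1,\Gamma_2$ and on everything outside the region between them. That region has wirings on its bottom and top only. By \eqref{eq:xi} and monotonicity, it has no open vertical crossing with probability at least $e^{-\cp(S')}$. In that case a dual path joins $\Gamma_1$ to $\Gamma_2$.

By the FKG inequality, the windows are thus joined with probability at least
$$\phi^H(E_1)\,\phi^H(E_2)\,e^{-\cp(S')}.$$
The three factors decrease with the couplings. The Harris inequality and \eqref{eq:narrow} conclude the proof.
\end{proof}

\section{Proofs of Theorems \ref{thm:rsw}, \ref{thm:power} and \ref{thm:critical}}\label{sec:final}

\subsection{Proof of Theorem \ref{thm:rsw}}
Let $R$ be a rectangle of sides $3m$ and $m$. By Theorem \ref{thm:main} and Jensen's inequality, the number $\ell$ of Proposition \ref{prop:conc} is bounded for the capacity between its long sides. So this capacity exceeds $t$ with probability at most $Ce^{-ct}$.

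Consider the capacity between the inner and outer boundaries of $\bbA$. Split the outer boundary into its four sides, and apply Lemma \ref{lem:subadd}. For the top side, enlarge the inner boundary to the set of all vertices at or below its highest level. The corresponding term is then at most the capacity of the top rectangle of $\bbA$. The other sides are treated alike. Hence the capacity of $\bbA$ is at most a sum of four variables with exponential tails.

By \eqref{eq:xi}, a dual circuit has probability at least the exponential of minus that sum, for every boundary condition. Open circuits are dual circuits of the dual model, which has the same law up to a unit translation. \hfill$\rhd$

\subsection{Proof of Theorem \ref{thm:power}}
Let $\theta_n(x)$ be the probability that $x$ is connected to the boundary of $x+[-n,n]^2$, with wired boundary conditions. For large $n$ this box contains $c\log n$ nested annuli $\bbA_j$ around $x$ with no common tile. So $\theta_n(x)\le\prod_j(1-\pi(\bbA_j))$, and the factors are independent. By Theorem \ref{thm:rsw},
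\begin{equation}\label{eq:arm}
\bbE\,\theta_n(x)^k\le n^{-\alpha(k)},\qquad\text{with }\alpha(1)>0\text{ and }\alpha(k)\to\infty\text{ as }k\to\infty.
\end{equation}
The case $k=1$ shows that the plus state has zero magnetisation almost surely, so the Gibbs state is unique. It also gives the first inequality of the theorem. The second one is Jensen's inequality.

For the third one, consider the scales $m=2^j\le|x|$. At each scale take the annuli that surround the squares of the grid $m\bbZ^2$ within distance $6m$ of $\{0,x\}$. There are at most $C\log|x|$ of them. Suppose that each contains an open circuit, and that all the edges within distance $5$ of $\{0,x\}$ are open.

Then $0\lra x$. Otherwise a dual path, closed or infinite, separates $0$ from $x$. It meets the segment $[0,x]$ at a point $z$, at some distance $\rho>3$ from $\{0,x\}$, and its diameter is at least $\rho$. Choose $m=2^j$ with $3m<\rho\le6m$. The dual path must cross the open circuit around the square that contains $z$, which is impossible.

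The FKG inequality now gives $\langle\sigma_0\sigma_x\rangle\ge c\prod_\bbA\pi(\bbA)$. Since $-\bbE\log\pi(\bbA)\le C$, the result follows. \hfill$\rhd$

\subsection{Proof of Theorem \ref{thm:critical}}
Let $m$ be even and large. Denote by $\phi_\beta$ the wired measure on $[-2m,3m]^2$ with couplings $\beta J_e$. Let $E$ be the event that $[0,m]^2$ is connected to the boundary of $[-m,2m]^2$.

Fix $k\ge2$ with $\alpha(k)\ge10$. By \eqref{eq:arm}, Markov's inequality, a union bound and Theorem \ref{thm:rsw}, the following holds with a $\bbP$-probability that tends to $1$ as $m\to\infty$:
$$\max_{x\in[-m,2m]^2}\theta_{\lfloor\sqrt m\rfloor}(x)\le m^{-1/k},\qquad1-\phi_1(E)\ge\exp\big(-m^{1/(2k)}\big).$$
We work on this event.

For $0\le l\le m$, the event $E$ is decided by exploring, inside $[-m,2m]^2$, the clusters of the boundary of $[-l,m+l]^2$. A given edge is revealed only if one of its endpoints is connected to that boundary. For all but $C\sqrt m$ values of $l$, this requires a connection to distance $\lfloor\sqrt m\rfloor$. By monotonicity, for every $\beta\le1$, the probability of being revealed is at most $Cm^{-1/k}$ on average over $l$. So {\bf (A3)} gives
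$$\frac d{d\beta}\phi_\beta(E)\ge2J_-\sum_e\mathrm{Cov}_{\phi_\beta}(\mathbf 1_E,\omega_e)\ge c\,m^{1/k}\phi_\beta(E)\big(1-\phi_\beta(E)\big).$$
Integrating, we get
$$\phi_\beta(E)\le\exp\big(m^{1/(2k)}-c(1-\beta)m^{1/k}\big).$$
Hence, for any $\eps_0>0$, one has $\bbE\phi_\beta(E)\le\eps_0$ for some even $m\le C_{\eps_0}(1-\beta)^{-4k}$.

Suppose that $0$ is connected to distance $N\geq Cm$. Then a connected set of $n\ge cN/m$ squares of the grid $m\bbZ^2$, containing the origin, all realise the corresponding translate of $E$. There are at most $C^n$ such sets. Each contains $n/25$ squares whose concentric boxes of side $5m$ have no common tile. By the domain Markov property and the independence of the couplings, the averaged probability of the connection is at most $C^n\eps_0^{n/25}$. Taking $\eps_0$ small proves the bound for $\beta<1$.

If $\beta>1$, there is $\beta'<1$ such that $(\beta J)^*\le\beta'J^*$ for all $J\in[J_-,J_+]$. So dual connections have exponentially small averaged probabilities. By the Borel--Cantelli lemma, only finitely many dual circuits surround the origin. Hence there is an infinite open cluster almost surely, and $\bbE\langle\sigma_0\rangle^+_\beta>0$ by translation invariance. \hfill$\rhd$

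\appendix
\section{Results quoted from the literature}\label{sec:app}

\noindent{\bf (A1)} \cite[Chapters 1--4 and 6]{Gr}. Random-cluster measures with cluster weight $2$ and arbitrary positive couplings are monotonic and satisfy the FKG inequality. They increase with the couplings and with the wirings, and they have the finite energy and domain Markov properties. On a planar graph, the dual configuration follows the random-cluster measure of the dual graph with couplings $J_e^*$. The Edwards--Sokal coupling gives $\langle\sigma_x\sigma_y\rangle=\phi(x\lra y)$ and the second equality in \eqref{eq:cap}. The Harris inequality states that two bounded decreasing functions of independent variables are positively correlated.

\medskip
\noindent{\bf (A2)} \cite[Theorem 6.7]{BLM}. Let $F$ be a function of finitely many independent variables, and let $F_i$ be its infimum over the $i$-th variable. If $\sum_i(F-F_i)^2\le v$ almost surely, then $\bbP(F>\bbE F+t)\le e^{-t^2/(2v)}$ for all $t>0$.

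\medskip
\noindent{\bf (A3)} \cite[Theorem 1.1]{DRT}. Let $\mu$ be a monotonic measure on $\{0,1\}^{\mathcal E}$, with $\mathcal E$ finite, and let $f:\{0,1\}^{\mathcal E}\to[0,1]$ be increasing. If a decision tree determines $f$ and reveals the coordinate $e$ with probability $\delta_e$, then $\mathrm{Var}_\mu(f)\le\sum_e\delta_e\,\mathrm{Cov}_\mu(f,\omega_e)$.

\end{document}
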